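\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathsf b}
\newcommand{\ee}{\mathbf e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}

\title{The ballistic transition of weakly disordered random walks in the plane: sharpness and logarithmic correction to the speed}
\author{Claude}
\date{Autonomous unpublished manuscript}

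\begin{document}
\maketitle

\begin{abstract}
A sharp ballistic transition is proved for random walks in a weakly disordered i.i.d.\ environment on $\Z^2$, with no symmetry assumption. Given the law of the disorder, Sznitman's condition $(T)$ holds for every value $\lambda\in\R^2$ of the mean drift except one. At the exceptional value $\lambda_c$ the walk is diffusive. Moreover, if the local drift has a non-degenerate covariance, the speed near $\lambda_c$ is asymptotic to $M(\lambda-\lambda_c)/\log(1/|\lambda-\lambda_c|)$ for an invertible matrix $M$. Thus the mobility vanishes although the diffusivity is positive, as predicted in the physics literature of the 1980s. In particular, the rough path invariance principle for ballistic walks applies to all mean drifts but one. We also exhibit a ballistic i.i.d.\ environment with non-zero area anomaly.
\end{abstract}

\section{Introduction}

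The theory of ballistic random walks in random environment (RWRE) grew out of the regeneration structure of Sznitman and Zerner \cite{SZ99}. Under Sznitman's condition $(T)$ the regeneration times have all moments \cite{Szn01}, and a detailed limit theory follows. In particular, Lopusanschi and Orenshtein \cite{LO} proved an invariance principle in the rough path topology, with a deterministic correction of the second level called the area anomaly. See \cite{Ore21,BBOS} for later developments.

These results leave a basic question aside: which environments are ballistic? In dimension one the answer is explicit \cite{Sol75}. In higher dimension there are criteria in terms of exit probabilities \cite{BDR14}, and a recent preprint shows that directional transience implies a non-zero speed \cite{OAI}. Neither tells us how large the set of non-ballistic laws is. The mean drift determines directional transience in Dirichlet environments \cite{Tou}, but it does not in general \cite{BSZ03}.

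The question is already non-trivial for a perturbation of size $\eps$ of simple random walk. Kalikow's condition \cite{Kal81} covers mean drifts larger than a constant times $\eps^2$, and Sabot \cite{Sab04} expanded the speed at low disorder. In dimension $d\ge3$, certain smaller powers of $\eps$ were reached in \cite{Szn03,RS19}. At fixed $\eps$ each of these results leaves an open set of drifts undecided.

Our first result, Theorem \ref{thm:sharp}, settles the question for weak disorder in the plane: exactly one mean drift $\lambda_c$ is not ballistic. The second, Theorem \ref{thm:speed}, shows that the speed near $\lambda_c$ is smaller than linear by a logarithmic factor. So the Einstein relation, which holds in reversible and in balanced environments \cite{GMP12,Guo16}, fails here. Logarithmic corrections in dimension two were predicted by Derrida and Luck \cite{DL83}, Luck \cite{Luc83} and Fisher \cite{Fis84}; see also \cite{BG90}. The flow \eqref{eq:flowg}--\eqref{eq:flowmu} below is a rigorous form of the one-loop computation in that literature.

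To reach drifts arbitrarily close to $\lambda_c$ one has to control the walk on arbitrarily large scales on which it is not ballistic. For symmetric laws in dimension $d\ge3$ this was done by Bricmont and Kupiainen \cite{BK91}, and later in \cite{SZ06,BZ07,BB15}. There the disorder contracts under a change of scale at first order. In the plane it does not, and this case is listed as an open problem in \cite[Section 0.5]{Bau13}. From these works we take the resolvent expansion, the comparison of kernels in H\"older norms \cite{SZ06}, and the principle that isolated bad regions become harmless on larger scales. We combine them with a second order analysis and with a coarse grained form of Kalikow's argument.

\subsection{Structure of the paper}
Section \ref{sec:basics} introduces the model and its effective parameters. The two theorems are stated in Section \ref{sec:results}. Section \ref{sec:appl} draws the consequences for rough paths and answers a question of \cite{LO} on the area anomaly. The theorems are proved in Section \ref{sec:proof}.

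\section{Basic notions}\label{sec:basics}

Let $\mathcal E=\{\pm e_1,\pm e_2\}$. Let $\xi(x,\cdot)$, $x\in\Z^2$, be i.i.d.\ vectors in $[-1,1]^{\mathcal E}$ with $\sum_e\xi(x,e)=0$. Assume that $\sum_e\xi(0,e)e$ has mean zero, and denote its covariance matrix by $\mathcal C$. For $0<\eps\le\frac1{16}$ and $\lambda\in\R^2$ with $|\lambda|\le\frac14$, set
\begin{equation}\label{eq:model}
\om(x,e)=\tfrac14+\tfrac12\lambda\cdot e+\eps\,\xi(x,e).
\end{equation}
The local drift $d(x)=\sum_e\om(x,e)e$ has mean $\lambda$. Every i.i.d.\ environment uniformly close to simple random walk has this form.

We write $\pr,\E$ for the law of the environment, $P_{x,\om},E_{x,\om}$ for the quenched law of the walk $X$, and $\pr_0=\E P_{0,\om}$ for the annealed law. The generator is $\mathcal Lf(x)=\sum_e\om(x,e)(f(x+e)-f(x))$. The symbol $|\cdot|$ denotes the Euclidean norm or the corresponding operator norm.

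\begin{defn}
Condition $(T)$ holds if, for all $\ell$ in some non-empty open set of unit vectors and all $b>0$, the $\pr_0$-probability of reaching $\{x\cdot\ell<-bL\}$ before $\{x\cdot\ell>L\}$ decays exponentially in $L$.
\end{defn}

For uniformly elliptic i.i.d.\ environments in dimension at least two, $(T)$ implies that $X_n/n$ converges a.s.\ to a deterministic $v\ne0$ and that the regeneration times have all moments \cite{Szn01}.

We observe the walk at an independent geometric time $\tau_t\in\{0,1,\dots\}$ of mean $t\ge1$. The kernel of $X_{\tau_t}$ is $\Pi_t=(I-t\mathcal L)^{-1}$.

\begin{defn}[Effective parameters]
Let $b_t(x)=\sum_y\Pi_t(x,y)(y-x)$. The effective speed, mobility and covariance at time $t$ are
\[
v_t=\frac{\E b_t(0)}t,\qquad \mu_t=D_\lambda v_t,\qquad \Sigma_t=\frac1t\,\E\sum_y\Pi_t(0,y)\,y\otimes y .
\]
Put $a_t(x)=\sum_y\Pi_t(x,y)(y-x)^{\otimes2}-t\Sigma_t$. The effective disorder is the positive semi-definite matrix
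\[
g_t=\frac1{t^2\sqrt{\det\Sigma_t}}\;\Sigma_t^{-1/2}\Big(\sum_y\Cov\big(b_t(0),b_t(y)\big)\Big)\Sigma_t^{-1/2}.
\]
\end{defn}

A dot denotes the derivative in $\lambda$ along a unit vector $\ee$. Differentiating the probability of a path gives
\begin{equation}\label{eq:girsanov}
\dot\Pi_tf(x)=E_{x,\om}[f(X_{\tau_t})\mathcal M_{\tau_t}],
\end{equation}
where $\mathcal M$ is a martingale with bounded increments. Hence $\|\dot\Pi_tf\|_\infty\le C\sqrt t\,\|f\|_\infty$.

\section{Main results}\label{sec:results}

\begin{thm}[Sharpness]\label{thm:sharp}
There is an absolute constant $\eps_0>0$ with the following property. For every law of $\xi$ and every $\eps\le\eps_0$ there is a point $\lambda_c=O(\eps^2)$ such that:
\begin{enumerate}
\item[(i)] if $\lambda\ne\lambda_c$, the walk satisfies $(T)$, and so has a speed $v(\lambda)\ne0$;
\item[(ii)] if $\lambda=\lambda_c$, then for a.e.\ $\om$ the process $X_{\lfloor n\cdot\rfloor}/\sqrt n$ converges in law under $P_{0,\om}$ to a Brownian motion with a deterministic non-degenerate covariance. In particular, the walk is not transient in any direction.
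\end{enumerate}
\end{thm}

\begin{thm}[Speed]\label{thm:speed}
Assume that the smallest eigenvalue $\sigma^2$ of $\mathcal C$ is positive.
\begin{enumerate}
\item[(i)] For $\eps\le\eps_0(\sigma)$ there is an invertible matrix $M$ such that
\[
v(\lambda)=\frac{(M+o(1))(\lambda-\lambda_c)}{\log(1/|\lambda-\lambda_c|)}\qquad\text{as }\lambda\to\lambda_c .
\]
\item[(ii)] If $\mathcal C=\sigma^2I$, then as $\eps\to0$, uniformly in $\lambda\neq\lambda_c$,
\[
v(\lambda)=\frac{(I+o(1))(\lambda-\lambda_c)}{1+\frac4\pi\sigma^2\eps^2\log(1/|\lambda-\lambda_c|)} .
\]
\end{enumerate}
\end{thm}

\begin{rem}
If the law of $\xi$ is invariant under $e\mapsto-e$, uniqueness forces $\lambda_c=0$. Then every non-zero bias makes the walk ballistic. If $\mathcal C$ is invertible, the derivative of the speed at zero bias nevertheless vanishes. Some assumption on $\mathcal C$ is needed for this, since $v(\lambda)=\lambda$ when $\mathcal C=0$.
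\end{rem}

\section{Applications}\label{sec:appl}

\subsection{Convergence as rough paths}
Assume $(T)$, and let $\bar X_n=X_n-nv$. By \cite[Theorems 3.3 and 5.3]{LO}, the rescaled lift of $\bar X$ converges under $\pr_0$ in the $\alpha$-H\"older rough path topology, for all $\alpha\in(\frac13,\frac12)$. The limit is a Stratonovich Brownian rough path with $(t-s)\Gamma$ added to its second level. The area anomaly $\Gamma$ is the expected signed area of $\bar X$ over a regeneration interval, divided by the expected length of the interval. Theorem \ref{thm:sharp} identifies the weakly disordered planar walks to which this applies.

\begin{cor}
For $\eps\le\eps_0$, directional transience, condition $(T)$, and $\lambda\ne\lambda_c$ are equivalent. Each implies that the regeneration times have all moments and that the above convergence holds.
\end{cor}

This confirms, for these environments, the conjecture recalled in \cite[Remark 5.4]{LO}.

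\subsection{A non-zero area anomaly}
Problem 5.7 of \cite{LO} asks whether $\Gamma$ can be non-zero in the ballistic class. The following answer is independent of our main results.

\begin{prop}
Let $(w_x)_{x\in\Z^2}$ be i.i.d.\ in $[\frac14,\frac34]$, non-constant, with mean $\bar w\ne\frac12$. Set
\[
\om(x,e_1)=pw_x,\quad \om(x,-e_1)=p(1-w_x),\quad \om(x,e_2)=1-p-\delta,\quad \om(x,-e_2)=\delta .
\]
If $p>0$ is small, and then $\delta>0$ is small, this uniformly elliptic environment satisfies $(T)$ and has $\Gamma\ne0$.
\end{prop}

\begin{proof}
All local drifts have vertical component at least $1-p-2\delta$, which gives $(T)$. The regeneration times in direction $e_2$ are those of a homogeneous walk, so they have exponential tails uniformly in small $\delta$. The law of a regeneration piece converges in total variation as $\delta\to0$. Hence the formula for $\Gamma$ is continuous at $\delta=0$, and it suffices to treat that case.

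A piece now consists of a geometric number of steps of a one-dimensional RWRE $Y$, followed by a step $e_2$. Let $q=1-p$ and let $d_j$ be the annealed mean of $Y_{j+1}-Y_j$. The mean length is $1/q$, and $v=(q\sum_jp^{j+1}d_j,\,q)$. The area is
\[
\tfrac12\sum_{i<j}\big(\Delta\bar X^1_i\Delta\bar X^2_j-\Delta\bar X^2_i\Delta\bar X^1_j\big).
\]
The first products have mean zero. In the second ones $\Delta\bar X_i^2=-q$. Therefore
\[
\Gamma^{1,2}=\frac{q^2}2\sum_{j\ge0}jp^j(pd_j-v^1)=\frac{q^2}2\sum_{j\ge0}p^{j+1}\Big(j-\frac pq\Big)(d_j-d_0).
\]
We have $d_1=d_0$, while the return to the origin at time two gives $d_2-d_0=2(1-2\bar w)\Var(w_0)$. So $\Gamma^{1,2}=2(1-2\bar w)\Var(w_0)\,p^3+O(p^4)$.
\end{proof}

Our method is perturbative, and it leaves the following question open.

\begin{prob}
At arbitrary disorder, does the set of non-ballistic laws have empty interior among uniformly elliptic i.i.d.\ laws on $\Z^2$?
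\end{prob}

\section{Proof of Theorems \ref{thm:sharp} and \ref{thm:speed}}\label{sec:proof}

We follow the effective parameters along the times $t=2^k$, as long as the mean of $b_t$ is smaller than its fluctuations. Either this goes on forever, or the mean takes over and the walk is ballistic. There are six steps:
\begin{itemize}
\item Estimates on traps and on regularity, which use no expansion.
\item The induction hypothesis and our conventions.
\item The size of the fluctuations of $\Pi_t$ and $\dot\Pi_t$.
\item The second order flow of $\Sigma_t$, $g_t$ and $\mu_t$.
\item Kalikow's argument on a large scale.
\item The critical point and the speed.
\end{itemize}

\subsection*{Step 1: Traps and regularity}

The radii $r,r'$ are powers of two, and $B(x,r)=\{y:|y-x|_\infty\le r\}$. For a finite set $D$, let $T(D)$ be the maximal expected exit time from $D$. For $z\in r\Z^2$ define
\begin{align*}
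H_r(z)&=-\log\min_{x,z'}P_{x,\om}\big(X\text{ hits }B(z',r)\text{ before leaving }B(z,4r)\big),\\
1/\Lambda_z(r,r')&=\min_{|x-z|_\infty=2r}P_{x,\om}\big(X\text{ hits }\{|y-z|_\infty=r'\}\text{ before }B(z,r)\big),\qquad r'\ge 2r .
\end{align*}
In the first line $x\in B(z,r)$, and $z'$ is one of the four neighbors of $z$ in $r\Z^2$. By the strong Markov property, the walk follows a given path $z_0,z_1,\dots$ of $r\Z^2$, staying within distance $4r$ of it, with probability at least $\exp(-\sum_i H_r(z_i))$.

Let $e^{-H^\circ_r(z)}$ be the minimum, over $|x-z|_\infty=2r$, of the probability that the trace of the walk contains a circuit around $B(z,r)$ before the walk leaves $\{r<|y-z|_\infty<3r\}$. Lengthwise crossings of four overlapping rectangles produce such a circuit. So, for $r\ge64$, $H_r^\circ(z)$ is at most the sum of a bounded number of variables $H_{r/64}$.

Call $z$ \emph{$r$-regular} if
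\[
H_r(z)\le h_0,\qquad T(B(z,r))\le h_0r^2,\qquad \Lambda_z(r,2M_0r)\le M_0^{1/8},
\]
and if the following \emph{holding property} is satisfied: from every point of $B(z,r)$, the walk stays in $B(z,2r)$ for $r^2$ steps with probability at least $1/h_0$. We choose $h_0$ and the power of two $M_0$ so that these inequalities hold, with room to spare, for Brownian motions whose covariance is within $\frac14$ of $\frac12I$. This is possible because for them $\Lambda$ is of order $\log M_0$.

\begin{lem}\label{lem:apriori}
Let $\delta(r)\to0$ as $r\to\infty$, and assume that $\pr(0\text{ is not $r$-regular})\le\delta(r)$ for all $r\le L$. There is an absolute constant $\alpha\in(0,\frac14]$ such that the following holds for every $q<\infty$, with constants depending only on $q$ and $\delta(\cdot)$.
\begin{enumerate}
\item[(i)] $\E e^{qH_r(0)}+\E e^{qH_r^\circ(0)}\le C$ for $r\le L$.
\item[(ii)] $\|\Lambda_0(r,r')\|_{L^q}\le C(r'/r)^{1/4}$ for $2r\le r'\le L$.
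\item[(iii)] $\|T(B(0,r))\|_{L^q}\le Cr^2$ for $r\le L/8$.
\item[(iv)] For $\sqrt t\le L/32$ and $u\ge1$,
\[
\E\max_{x\in B(0,\sqrt t)}P_{x,\om}\Big(\max_{j\le\tau_t}|X_j-x|>u\sqrt t\Big)\le Ce^{-cu}.
\]
\item[(v)] For $\sqrt t\le L/32$ there is $Z$ with $\|Z\|_{L^q}\le C$ such that, whenever $\|f\|_\infty\le1$ and $F$ is $\Pi_tf$ or $\dot\Pi_tf/\sqrt t$,
\[
|F(x)-F(y)|\le Z\,(|x-y|/\sqrt t)^\alpha,\qquad x,y\in B(0,\sqrt t).
\]
\end{enumerate}
\end{lem}

\begin{proof}
On bounded scales everything follows from uniform ellipticity.

(i) Let $r'=2^{12}r$. A walk started in $B(0,r')$ reaches each square $\{|y|_\infty=jr\}$ with $2^{12}<j<2^{13}$. It can then follow this square into any of the four neighboring boxes. So $H_{r'}(0)$ is at most the sum of $H_r$ over the grid points of any one of these squares. At least $400$ of the sums are independent, and the terms of each split into $81$ classes of independent variables.

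Put $A=e^{qh_0}+1$, and suppose that $\E e^{\theta H_r(0)}\le A$ for some $\theta\le q$. By H\"older's and Markov's inequalities, $\pr(H_{r'}(0)>h)\le A'e^{-4\theta h}$, where $A'$ depends only on $A$. Consequently
\[
\E e^{\min(2\theta,q)H_{r'}(0)}\le e^{qh_0}+(1+3A')\,\delta(r')^{1/3}\le A
\]
as soon as $r'\ge r_0(q)$. On the scales below $r_0$ the supposition holds for a small $\theta$. A bounded number of doublings brings $\theta$ to $q$, where it stays.

(ii) With $r_j=M_0^jr$, we have $\Lambda_0(r,r')\le\prod_{j:\,2r_j<r'}\Lambda_0(r_j,2r_{j+1})$. The factors of a given parity are independent. Each has bounded moments of all orders, by (i) on scale $r_j/8$. By regularity, its $L^{2q}$ norm is therefore at most $M_0^{1/4}$ when $r_j$ is large. Apply the Cauchy--Schwarz inequality.

(iii) Let $S_r(z)=T(B(z,r))/r^2$ and $q>4$. We prove by induction on $r$ that $\pr(S_r(0)>wu_0)\le w^{-q}$ for all $w\ge1$, where $u_0\ge1$ is chosen below.

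Let $w$ be large, let $K\asymp w^{1/2}$ be a power of two, and suppose first that $\rho=r/K\ge1$. Cover $B(0,r)$ by $O(K^2)$ boxes $B(z,\rho)$. Counting excursions shows that the expected time spent in $B(z,\rho)$ before the exit is at most $\Lambda_z(\rho,4r)T(B(z,2\rho))$. If all the $\Lambda_z(\rho,4r)$ are at most $K^{1/2}$, it follows that $S_r(0)\le4K^{-3/2}\sum_zS_{2\rho}(z)$. For this to exceed $wu_0$, either one $S_{2\rho}(z)$ exceeds $cwu_0K^{3/2}$, or two with disjoint boxes exceed $cwu_0K^{-1/2}$. By (ii) and the induction hypothesis, for any $D$,
\[
\pr(S_r(0)>wu_0)\le C_DK^{-D}+CK^2(cwK^{3/2})^{-q}+CK^4(cwK^{-1/2})^{-2q}.
\]
This is at most $w^{-q}$ for $w\ge w_0$, with $w_0$ independent of $u_0$. If $K>r$, the same covering with $\rho=1$ bounds every $L^p$ norm of $S_r(0)$ by $C_pr^{1/4}\le C_p'w^{1/8}$, and the conclusion is the same. Finally, regularity allows us to choose $u_0$ with $\pr(S_r(0)>u_0)\le w_0^{-q}$ for all $r\le L$. This covers $w\le w_0$.

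(iv) Take $r\asymp\sqrt t$, with $t$ large. The $r$-regular points form a finitely dependent field of density close to one. By a Peierls argument, outside an event of probability $Ce^{-cu}$, every path that starts in $B(0,\sqrt t)$ and travels a distance $u\sqrt t$ meets $cu$ boxes $B(z,r)$ with $z$ regular. Each time the walk enters such a box far from those already counted, the holding property gives $\tau_t$ a chance at least $c$ to occur before the next one is entered.

(v) Let $h$ be $\mathcal L$-harmonic in $B(0,4r)$. By the maximum principle, there are paths from $0$ to the outside of $B(0,3r)$ on which $h\ge h(0)$, respectively $h\le h(0)$. A circuit meets both. Optional stopping from the points with $|x|_\infty=2r$ gives
\[
\osc_{B(0,r)}h\le\big(1-e^{-H^\circ_r(0)}\big)\osc_{B(0,4r)}h .
\]
Along powers of four these factors are independent. For large $r$ their $L^q$ norms are below an absolute constant smaller than one. So the oscillation decreases from scale $r'$ to scale $r$ by a factor of $L^q$ norm at most $C(r/r')^{4\alpha}$.

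In a box $D$, the function $F$ differs from the harmonic function with the same boundary values by at most $C(T(D)/t)^{1/2}$. This follows from the strong Markov property at the exit time, together with \eqref{eq:girsanov} in the case of $\dot\Pi_t$. Take $D$ of radius $r'\asymp(r\sqrt t)^{1/2}$. By (iii), the $L^q$ norm of $\sup_f\osc_{B(z,r)}F$ is at most $C(r/\sqrt t)^{2\alpha}$. Now take $q$ large, maximize over the $O(t/r^2)$ centers $z$, and sum over $r$.
\end{proof}

\subsection*{Step 2: The induction}

For Theorem \ref{thm:sharp} put $\sigma=1$ and $a_0=0$. For Theorem \ref{thm:speed} take $\sigma$ as stated there and $a_0=\frac12$. Constants may depend on $\sigma$. Set
\[
\beta=\frac{\log2}{2\pi},\qquad N_k=k+\frac1{4\beta\sigma^2\eps^2},\qquad \rho_k=2^{-k/2}N_k^{-0.51},\qquad A_0=2+\frac{16}{\sigma^2},
\]
\[
\mathcal D_k=\{\lambda:\ |\lambda|\le\eps\text{ and }|v_{2^j}(\lambda)|\le\rho_j\text{ for }0\le j\le k\}.
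\]
With $t=2^k$ and $N=N_k$, let $\mathbf I(k)$ be the following statement.
\begin{enumerate}
\item[(a)] $|\Sigma_t-\frac12I|\le\frac14-N^{-1/200}$.
\item[(b)] The eigenvalues of $\beta Ng_t$ lie in $[a_0,A_0]$.
\item[(c)] With probability at least $1-N^{-2}$, for all $x\in B(0,N\sqrt t)$,
\[
|b_t(x)|\le N^{-1/4}\sqrt t,\qquad|a_t(x)|\le N^{-1/4}t,\qquad E_{x,\om}\max_{j\le\tau_t}|X_j-x|^4\le N^{1/8}t^2 .
\]
\item[(d)] $|\mu_t^{-1}|\le N^{3A_0}$, $\ |\mu_{2t}\mu_t^{-1}-I|\le N^{-1/3}$, and $|v_{2t}-v_t|\le t^{-1/2}N^{-0.9}$.
\end{enumerate}

\begin{prop}\label{prop:flow}
If $\eps$ is small, then $\mathbf I(k)$ holds for all $k\ge0$ and $\lambda\in\mathcal D_k$. Moreover, there is $C_1$ such that, if $k\ge C_1\log N_k$ and $\Sigma,g,\mu$ denote the parameters at time $2^{k-1}$, then
\begin{align}
\Sigma_{2^k}&=\Sigma+O(N_k^{-1.01}),\label{eq:flowS}\\
g_{2^k}&=g+\beta(g\tr g-3g^2)+O(N_k^{-2.01}),\label{eq:flowg}\\
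\mu_{2^k}&=\big(I-\beta\Sigma^{1/2}g\Sigma^{-1/2}+O(N_k^{-1.01})\big)\mu .\label{eq:flowmu}
\end{align}
Uniformly in $k\le C_1\log N_k$, as $\eps\to0$,
\begin{equation}\label{eq:early}
\Sigma_{2^k}=\tfrac12I+o(1),\qquad\beta N_kg_{2^k}=\mathcal C/\sigma^2+o(1),\qquad\mu_{2^k}=I+o(1).
\end{equation}
\end{prop}

The proof is completed in Step 4. At time one, $b_1=\Pi_1d$, and $\Pi_1$ is within $O(\eps)$ of the corresponding kernel of simple random walk. So, for $|\lambda|\le\eps$,
\begin{equation}\label{eq:start}
v_1=\lambda+O(\eps^2),\quad\mu_1=I+O(\eps),\quad\Sigma_1=\tfrac12I+O(\eps),\quad g_1=4\eps^2\mathcal C+O(\eps^3).
\end{equation}

\begin{lem}\label{lem:regular}
If $|\lambda|\le\eps$ and $\mathbf I(j)$ holds for $j<k$, then Lemma \ref{lem:apriori} applies with $L=N_k^{1/8}2^{k/2}$ and a function $\delta(\cdot)$ depending only on $\sigma$.
\end{lem}

\begin{proof}
Consider any sequence of such data and of radii $r\le L$ tending to infinity. If $r\le N_0^{1/8}$, then $\eps r\to0$. By the martingale functional CLT, the walk rescaled by $r$ converges to Brownian motion, whatever the environments and starting points.

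Otherwise choose $t=2^j$, $j<k$, with $r^2/t\asymp N_j^{1/4}$, and note that $N_j\to\infty$. Observe the walk at sums of independent copies of $\tau_t$. Work on the event in (c), over $O(r^2/t)$ such steps. The accumulated drift is $O(\sqrt t)=o(r)$, each conditional covariance is $t(\Sigma_t+o(1))$, and the fourth moments of the maximal displacements add up to $o(r^4)$. The same theorem shows that, from any starting points of size $O(r)$, the rescaled walks converge along subsequences to Brownian motions with covariance within $\frac14$ of $\frac12I$.

So the origin is eventually $r$-regular on these events. For the bound on $T$, iterate a lower bound on the probability of leaving within $r^2$ steps.
\end{proof}

\paragraph{Asymptotic notation.}
In Steps 3--5 we argue along an arbitrary sequence of data (the law of $\xi$, $\eps$, $\lambda$, $k$) such that $N:=N_k\to\infty$, $\lambda\in\mathcal D_k$, and $\mathbf I(j)$ holds for $j<k$. A statement that eventually holds along every such sequence holds whenever $N_k$ exceeds a threshold. It then holds for all $k$ if $\eps$ is small. Passing to a subsequence, we are either in the \emph{early case} $k=O(\log N)$ or in the \emph{late case} $k/\log N\to\infty$.

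The \emph{window} consists of the powers of two $t\ge1$ with $N^{-O(1)}2^k\le t\le2^k$. The letter $n$ denotes a power of two with $2\le n\le2N^{1/10}$. We put
\[
K=\sqrt n,\qquad\psi=N^{-1/2},\qquad R=\log^2N .
\]
Write $Z\prec y$, or $Z=O_\prec(y)$, if $\|Z\|_{L^q}\le N^{o(1)}y$ for every $q$. This is a moment version of the stochastic domination of \cite{EKY}. Such bounds are uniform in any parameters. They are stable under products, integration over parameters, and maxima of $N^{O(1)}$ terms. For a random field or kernel we write $Z^\circ=Z-\E Z$.

\paragraph{Norms and locality.}
Let $\gamma=\alpha/2$ and $\vartheta=2^{k/2}\exp(-\log^{3/2}N)$. Define
\[
[f]_t=\sup_{x\ne y}|f(x)-f(y)|\Big(\frac{\sqrt t}{|x-y|+\vartheta}\Big)^\gamma,\qquad\|f\|_t=\|f\|_\infty+[f]_t .
\]
For a random field, the norm is that of its restriction to $B(0,\sqrt t)$. For a stationary random kernel $Y$, put $\|Y\|_t=\sup\|Yf\|_t$ over all $f:\Z^2\to\R$ of norm at most one. By stationarity, $\prec$-bounds extend to boxes of radius $N^{O(1)}\sqrt t$. Lemma \ref{lem:apriori}(v) gives $\|\Pi_t\|_t\prec1$, $\|\Pi_{nt}\|_t\prec1$ and $\|\dot\Pi_t\|_t\prec\sqrt t$.

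By Lemma \ref{lem:apriori}(iv) and \eqref{eq:girsanov}, stopping the walk at distance $R\sqrt t$ changes the rows of $\Pi_t$ and $\dot\Pi_t/\sqrt t$, and their rescaled moments, by $O(e^{-c_qR})$ in $L^q$. Because of $\vartheta$, this error is smaller than every power of $N$ in the above norms too. The same is true for sums of covariances, as one sees by telescoping over the distances $2^iR\sqrt t$. We neglect such errors.

We may thus treat these kernels as \emph{local}: the row at $x$ is supported in $B(x,N^{o(1)}\sqrt t)$ and depends only on the environment there. Kernels at time $nt$ have a range $K$ times larger. In particular, $\prec$-bounds on norms multiply under composition.

\paragraph{The reference walk.}
For $|\Sigma-\frac12I|\le\frac13$, consider the continuous time walk with covariance $\Sigma$ that jumps by $\pm e_i$ at rate $(\Sigma^{ii}-|\Sigma^{12}|)/2$, by $\pm(e_1+e_2)$ at rate $(\Sigma^{12})_+/2$, and by $\pm(e_1-e_2)$ at rate $(\Sigma^{12})_-/2$. Given a \emph{base time} $t$ in the window, let $\mathcal H_m$ be its kernel at time $mt$, for $\Sigma=\Sigma_t$. Put
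\[
Q_n=\frac1n\int_0^\infty e^{-m/n}\mathcal H_m\,dm,\qquad Q=Q_1,\qquad\Delta=\Delta_t=\Pi_t-Q .
\]
We use the coordinates $(t\Sigma_t)^{-1/2}x$. In them, integrals are lattice sums weighted by the cell volume, and $\nabla^j$ denotes difference quotients of order $j$, centered in Taylor's formula. We write $b,a$ for $b_t,a_t$ in these coordinates. These are the first two moments of $\Delta$.

For stationary fields set $\la Z,Z'\ra=\int\Cov(Z(0),Z'(y))\,dy$, so that $g_t=\la b,b\ra$. Applying a deterministic convolution to $Z'$ multiplies $\la Z,Z'\ra$ by its total mass.

The density $h_m$ of $\mathcal H_m$ satisfies the usual bounds $\|\nabla^jh_m\|_1\le Cm^{-j/2}$ and $\|\nabla^jh_m\|_\infty\le Cm^{-1-j/2}$, with exponential tails on scale $\sqrt{1+m}$. The difference of the densities for two matrices $\Sigma,\Sigma'$ satisfies them with an extra factor $|\Sigma-\Sigma'|$. Also
\begin{equation}\label{eq:hessian}
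\nabla^2h_m(0)=-\frac{I}{2\pi m^2}+O(m^{-3}),\qquad m\ge1 .
\end{equation}
Only times $m\le N^{O(1)}$ will matter.

Let $Y$ be a local kernel with $Y1=0$ and $\|Y\|_t\prec y$, and let $b_Y,a_Y$ be its first two moments. Subtracting a Taylor polynomial from $F$ and cutting off at the range of $Y$ gives, uniformly in $F$,
\begin{equation}\label{eq:taylor}
\begin{gathered}
\|YF\|_t\prec y\min\big([F]_t,\|\nabla F\|_\infty\big),\\
YF=b_Y\cdot\nabla F+O_\prec(y\|\nabla^2F\|_\infty)=b_Y\cdot\nabla F+\tfrac12a_Y:\nabla^2F+O_\prec(y\|\nabla^3F\|_\infty).
\end{gathered}
\end{equation}

\paragraph{Change of scale.}
Define
\[
U=\tfrac1nI+(1-\tfrac1n)\Pi_{nt},\qquad\bar U=\tfrac1nI+(1-\tfrac1n)Q_n,\qquad G=(n-1)\bar U .
\]
Then $U=(n-(n-1)\Pi_t)^{-1}$ and $\bar U=(n-(n-1)Q)^{-1}$. The resolvent identity yields
\begin{equation}\label{eq:res}
U=\bar U+G\Delta U,\qquad\Pi_{nt}-Q_n=nU\Delta\bar U,\qquad\dot\Pi_{nt}=nU\dot\Pi_tU .
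\end{equation}
Apply $\Pi_{nt}-I=nU(\Pi_t-I)$ to linear and quadratic functions. In the coordinates of the base time, which are kept fixed when we differentiate, this gives
\begin{equation}\label{eq:moments}
b_{nt}=nUb,\qquad\dot b_{nt}=nU\big(\dot b+(n-1)\dot\Pi_tUb\big),\qquad\Sigma_{nt}=I+\E\,U(a+x\otimes b+b\otimes x)(0).
\end{equation}
In the last formula $\Sigma_{nt}$ stands for $\Sigma_t^{-1/2}\Sigma_{nt}\Sigma_t^{-1/2}$.

\subsection*{Step 3: The size of the fluctuations}

We begin with the linearized change of scale.

\begin{lem}\label{lem:linear}
Let $Y$ be a stationary local kernel with $Y1=0$ and $\|Y\|_t\prec y$, where $y\ge N^{-O(1)}$. Then
\[
\|n\bar UY\bar U\|_{nt}\prec K|\E b_Y|+|\E a_Y|+|\la b_Y,b_Y\ra|^{1/2}+K^{-\gamma}y\prec K|\E b_Y|+y .
\]
\end{lem}

\begin{proof}
Let $\|f\|_{nt}\le1$, so that $[f]_t\le K^{-\gamma}$. Expand both factors $\bar U$. By \eqref{eq:taylor}, the terms with $I$ on the left are $O_\prec(y/K)$ in $\|\cdot\|_t$, hence $O_\prec(yK^{\gamma-1})$ in $\|\cdot\|_{nt}$. The term $Q_nYf$ is $O_\prec(yK^{-\gamma})$. It remains to bound
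\[
nQ_nYQ_nf=\int_0^\infty e^{-m/n}Q_nY\mathcal H_mf\,dm .
\]
The part $m\le1$ is again $O_\prec(yK^{-\gamma})$. For $m\ge1$ and $j\ge1$,
\[
\|\nabla^j\mathcal H_mf\|_\infty\le Cd_j(m),\qquad d_j(m):=K^{-\gamma}m^{(\gamma-j)/2}.
\]
Expand $Y\mathcal H_mf$ to second order. The remainder integrates to $O_\prec(yK^{-\gamma})$. The means of $b_Y$ and $a_Y$ contribute $O(K|\E b_Y|+|\E a_Y|)$.

Let $\chi$ be a component of $b_Y^\circ$ (then $j=1$) or of $a_Y^\circ$ (then $j=2$), and let $F$ be the derivative of $\mathcal H_mf$ that it multiplies. We claim that, on boxes of polynomial size,
\begin{equation}\label{eq:avg}
\sup|\mathcal H_w\chi|\prec\Xi(w):=\la\chi,\chi\ra^{1/2}w^{-1/2}+yw^{-2/3}.
\end{equation}
This is clear for $w\le1$. For $w\ge1$, locality shows that $\mathcal H_w\chi(0)$ has variance $\la\chi,\chi\ra\|h_w\|_2^2+O_\prec(y^2w^{-3/2})$, and $p$-th cumulant $O_\prec(y^pw^{1-p})$ for $p\ge3$. This bounds all its moments. The supremum is handled by a net of polynomial size, since $\mathcal H_w\chi$ has Lipschitz constant $O_\prec(y)$.

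Now let $\varphi=h_u(x-\cdot)F$ and $w=\min(u,m)$. Then $\|\varphi\|_1+w\|\nabla^2\varphi\|_1\le Cd_j(m)$. With $\mathcal A$ the generator of $\mathcal H$, write $\varphi=\mathcal H_w\varphi-\int_0^w\mathcal H_{w'}\mathcal A\varphi\,dw'$. By the symmetry of $\mathcal H$ and \eqref{eq:avg}, we get $\sup|\mathcal H_u(\chi F)|\prec d_j(m)\Xi(w)$, uniformly in $f$. Since $\mathcal H_u=\mathcal H_{u/2}\mathcal H_{u/2}$,
\[
\|Q_n(\chi F)\|_{nt}\prec\frac{d_j(m)}n\int_0^\infty e^{-u/n}\big(1+(n/u)^{\gamma/2}\big)\,\Xi(\min(u,m))\,du\le Cd_j(m)\big(\Xi(m)+\Xi(n)\big).
\]
Integrate against $e^{-m/n}dm$ over $m\ge1$, recalling that $\gamma\le\frac18$ and $\la\chi,\chi\ra\prec y^2$. The result is $O_\prec(\la\chi,\chi\ra^{1/2}+yK^{-\gamma})$ for $j=1$, and $O_\prec(yK^{-\gamma})$ for $j=2$.
\end{proof}

Suppose now that $\|\Delta_t\|_t\prec\phi$, where $\psi\le\phi\le N^{-c}/n$. Then $\|U-\bar U\|_t\prec n\phi$. Replacing $U$ by $\bar U$ in \eqref{eq:moments} gives
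\begin{equation}\label{eq:crude}
\sqrt t\,|v_{nt}-v_t|\prec n\phi^2,\qquad|\Sigma_{nt}-\Sigma_t|\prec n^2\phi^2,\qquad|g_{nt}-g_t|\prec n^2\phi^3 .
\end{equation}
Here we used that, for fields of range $K$, the integral in $\la\cdot,\cdot\ra$ costs a factor $n$. Likewise,
\begin{equation}\label{eq:crudemu}
\|\dot\Pi_t\|_t\prec x\sqrt t\quad\Longrightarrow\quad|(\mu_{nt}-\mu_t)\ee|\prec n\phi x .
\end{equation}
If moreover $nt\le2^k$, then $\lambda\in\mathcal D_k$ and \eqref{eq:crude} give
\begin{equation}\label{eq:meandrift}
K|\E b|\prec N^{-0.51}+n^{3/2}\phi^2 .
\end{equation}
Also $\E a=0$, and $|g_t|\le C\psi^2$ by (b). So \eqref{eq:res} and Lemma \ref{lem:linear} yield
\begin{equation}\label{eq:improve}
\|\Delta_{nt}\|_{nt}\prec\psi+K^{-\gamma}\phi+n^3\phi^2 .
\end{equation}
The last term includes the change of the reference covariance from $\Sigma_t$ to $\Sigma_{nt}$.

\begin{lem}\label{lem:size}
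Throughout the window, $\|\Delta_t\|_t\prec\psi$.
\end{lem}

\begin{proof}
In the early case $N\asymp\eps^{-2}$, so $\|\Delta_1\|_1\le C\psi$. Apply \eqref{eq:improve} a bounded number of times.

In the late case it suffices to prove that $\|\Delta_t\|_t\prec N^{-c}$ throughout the window, for a fixed $c>0$. Indeed, \eqref{eq:improve} with $n\asymp\phi^{-1/5}$ replaces $\phi$ by $\max(\psi,\phi^{1+\gamma/10})$, and finitely many repetitions lead to $\psi$.

Take $n\asymp N^{1/10}$. We prove the required bound at time $nt$, using the base time $t$. Tile the plane by cells of side of order $\sqrt t$. Call a cell bad if $|b|$ or $|a|$ exceeds $CN^{-1/4}$ somewhere in it. By (c) and locality, the number of bad cells within the range of $U$ from $B(0,\sqrt{nt})$ is $O_\prec(1)$.

Next, $\sup_xnU(x,D)\prec K^{1/4}$ for every cell $D$. To see this, note that $nU(x,D)$ is at most one plus $1/t$ times the expected time spent in $D$ up to $\tau_{nt}$. By Lemma \ref{lem:apriori}(ii) and (iii), the walk spends an expected time $O_\prec(K^{1/4}t)$ in $D$ before reaching distance $R\sqrt{nt}$ from it. By (iv), the chance that it then returns before $\tau_{nt}$ is negligible.

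Let $\|\nabla^jf\|_\infty\le K^{-j}$ for $j\le3$. Then $\bar Uf$ satisfies the same bounds, and \eqref{eq:taylor} with $y=1$ gives
\[
\sup|(\Pi_{nt}-Q_n)f|=\sup|nU\Delta\bar Uf|\prec n\big(K^{-1}N^{-1/4}+K^{-3}\big)+K^{1/4}K^{-1}\prec K^{-3/4}.
\]
If only $\|f\|_{nt}\le1$, mollify $f$ on scale $K^{7/8}$ to obtain the bound $K^{-\gamma/8}+K^{-3/8}$. Interpolation with Lemma \ref{lem:apriori}(v) gives $\|\Pi_{nt}-Q_n\|_{nt}\prec N^{-c}$. Testing this on quadratic functions and taking expectations gives $|\Sigma_{nt}-\Sigma_t|\prec N^{-c}$. Hence $\|\Delta_{nt}\|_{nt}\prec N^{-c}$.
\end{proof}

Lemmas \ref{lem:size} and \ref{lem:apriori}(iv) imply part (c) of $\mathbf I(k)$. The last inequality of (d) is \eqref{eq:crude} with $n=2$. In the early case, \eqref{eq:start} and boundedly many applications of \eqref{eq:crude} and of \eqref{eq:crudemu} with $x=1$ give \eqref{eq:early} and the rest of $\mathbf I(k)$. Until the end of Step 4 we therefore assume that we are in the late case.

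\begin{lem}\label{lem:dot}
Throughout the window, $\|\dot\Pi_t\|_t\prec\sqrt t\,|\mu_t\ee|$ and $\|\dot\Pi^\circ_t\|_t\prec\psi\sqrt t\,|\mu_t\ee|$.
\end{lem}

\begin{proof}
By (d), all the numbers $|\mu_t\ee|$ in the window are comparable to one number $y\ge N^{-O(1)}$. Suppose that $\|\dot\Pi_t\|_t\prec x\sqrt t$ and $\|\dot\Pi^\circ_t\|_t\prec x'\sqrt t$ throughout the window. This is true for $x=x'=1$. Replacing $U$ by $\bar U$ in $\dot\Pi_{nt}=nU\dot\Pi_tU$ costs $O_\prec(n^3\psi x\sqrt t)$. By Lemma \ref{lem:linear}, applied to $\dot\Pi_t$ and to $\dot\Pi_t^\circ$, we may then replace $(x,x')$ by
\[
(y+x/K,\ \ x'/K+n^3\psi x).
\]
Take $n\asymp N^\eta$. Finitely many repetitions give $x=y$ and $x'=N^{3\eta}\psi y$. The number $\eta>0$ is arbitrary.
\end{proof}

\subsection*{Step 4: The second order flow}

We expand the parameters at the times $nt$ and $2nt$ around the same base time $t$, and subtract. Terms that depend on the details of scale $t$ cancel, and only the coefficient of $\log n$ survives.

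To make this precise, write
\[
G=\int\mathcal H_m\,\nu_n(dm),\qquad\nu_n=(1-\tfrac1n)\delta_0+(1-\tfrac1n)^2e^{-m/n}dm .
\]
Call a function of $m$ \emph{summable of size $y$} if it is $O_\prec(y(1+m)^{-3/2})$. For a function of $(m,m')$, with $s=m+m'$, we require instead the bound
\[
O_\prec\big(y(1+m)^{-3/2}(1+m')^{-3/2}+y(1+s)^{-5/2}\big).
\]
We have $|\nu_{2n}-\nu_n|\le C\min(1,\frac{1+m}n)e^{-m/2n}(\delta_0+dm)$. So the following rule holds for integrals against $\nu_n$ or $\nu_n\otimes\nu_n$.

\medskip\noindent
$(*)$ \emph{When $n$ is replaced by $2n$, the integral of a summable function of size $y$ changes by $O_\prec(y/K)$, and the integral of $\frac1{2\pi}(1+s)^{-2}$ changes by $\beta+O(1/K)$.}

\paragraph{Cumulants.}
A joint cumulant of entries of local fields and kernels vanishes unless their base points are within distance $N^{o(1)}$ of each other. In a cumulant term we may therefore insert smooth cutoffs of this width. We can then rewrite the cumulant as a combination of expectations over independent copies of the environment, and apply the norm bounds. If $\varphi$ is supported in such a region and $Y$ is as in \eqref{eq:taylor}, then $\|Y\mathcal H_m\varphi\|_t\prec y(1+m)^{-3/2}\|\varphi\|_t$. In particular, for stationary local fields $Z,Z'$ with norms $O_\prec(z)$ and $O_\prec(z')$,
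\begin{equation}\label{eq:cum}
\E[Y\mathcal H_mZ](0)\prec yz(1+m)^{-3/2},\qquad\la Z',Y\mathcal H_mZ\ra\prec yzz'(1+m)^{-3/2}.
\end{equation}
Indeed, centering $Y$, $Z$ and $Z'$ changes neither expression, so they are a second and a third cumulant.

Fix a unit vector $u$ and put $\bb=u\cdot b^\circ$ and $g=g_t$. Define a convolution operator $\mathsf B$ by $\mathsf B\varphi(0)=\E[\Delta(\varphi*\bb)](0)$. By \eqref{eq:taylor},
\[
\mathsf B\varphi=(gu)\cdot\nabla\varphi+O_\prec(\psi^2\|\nabla^2\varphi\|_\infty).
\]
Let $\mathsf A$ be a deterministic local convolution with $\mathsf A1=0$, norm $O_\prec(y)$ and first moment $J$. Then \eqref{eq:hessian} gives
\begin{equation}\label{eq:loop}
\E[\Delta\mathcal H_m\mathsf A\mathcal H_{m'}\bb](0)=\mathsf B\mathsf Ah_s(0)=-\frac{gu\cdot J}{2\pi(1+s)^2}+O_\prec\big(\psi^2y(1+s)^{-5/2}\big).
\end{equation}
Here and below, the range $s\le1$ is covered directly by the norm bounds.

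The third cumulant is smaller than \eqref{eq:cum} suggests.

\begin{lem}\label{lem:third}
Throughout the window, $c_t(m):=\la\bb,\Delta\mathcal H_m\bb\ra$ is summable of size $\psi^4$.
\end{lem}

\begin{proof}
Suppose that it is summable of size $\Theta$ for all $u$ and all $t$ in the window. By \eqref{eq:cum} this holds for $\Theta=\psi^3$. By \eqref{eq:res} and \eqref{eq:moments}, $c_{nt}(m')$ is a bounded multiple of an expression
\[
\la U\bb,\ nU\Delta\bar U\,\mathcal H'_{nm'}U\bb\ra
\]
in the coordinates of time $t$, where $\mathcal H'$ is built from $\Sigma_{nt}$ instead of $\Sigma_t$. We used here that a deterministic convolution of mass zero does not contribute.

Replace $\mathcal H'$ by $\mathcal H$ and each $U$ by $\bar U$. By \eqref{eq:crude} and the argument for \eqref{eq:cum} at time $nt$, the error is summable of size $n^C\psi^4$, with $C$ absolute. What remains is $\la\bb,\Delta\,n\bar U^2\mathcal H_{nm'}\bb\ra$. The operator $n\bar U^2$ is a mixture of the $\mathcal H_m$ with weight at most $n^{-1}(\delta_0+(2+m)e^{-m/n}dm)$. The integral of $(1+m+nm')^{-3/2}$ against this weight is at most $CK^{-1}(1+m')^{-3/2}$.

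So $\Theta$ may be replaced by $\Theta/K+n^C\psi^4$. Iterate with $n\asymp N^\eta$, where $\eta>0$ is arbitrary.
\end{proof}

From now on $n\asymp N^{1/10}$ and $2nt=2^k$. By \eqref{eq:meandrift}, $K|\E b|\prec N^{-0.51}$. We shall use the expansion
\begin{equation}\label{eq:expand}
U=\bar U\big(I+\Delta G+\dots+(\Delta G)^{j-1}\big)+O_\prec\big((n\psi)^j\big),
\end{equation}
which follows by iterating \eqref{eq:res}.

\paragraph{The covariance.}
In the last formula of \eqref{eq:moments}, the mean of $b$ contributes $O(|\E b_{nt}||\E b|)=O_\prec(N^{-1.02})$. The rest is $\E U\zeta(0)$, where $\zeta=a+x\otimes b^\circ+b^\circ\otimes x$ is centered. The function $\E[\Delta G\zeta]$ is affine and $\bar U$ is symmetric. Hence
\[
\E U\zeta(0)=\int\E[\Delta\mathcal H_m\zeta](0)\,\nu_n(dm)+O_\prec(n^{5/2}\psi^3).
\]
As in \eqref{eq:cum}, the integrand is summable of size $\psi^2$. By $(*)$, $\Sigma_{2nt}-\Sigma_{nt}\prec N^{-1.02}$. This proves \eqref{eq:flowS}.

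\paragraph{The disorder.}
By \eqref{eq:expand},
\begin{equation}\label{eq:V}
\la U\bb,U\bb\ra=u\cdot gu+2\int c_t\,d\nu_n+\iint(2c'+c'')\,d\nu_n\,d\nu_n+O_\prec(n^4\psi^5),
\end{equation}
where
\[
c'(m,m')=\la\bb,\Delta\mathcal H_m\Delta\mathcal H_{m'}\bb\ra,\qquad c''(m,m')=\la\Delta\mathcal H_m\bb,\Delta\mathcal H_{m'}\bb\ra .
\]
We first center each $\Delta$. For a leftmost factor this changes nothing. The kernel $\E\Delta$ has first moment $\E b$ and second moment zero. So, as the second $\Delta$ in $c'$, it contributes
\[
O_\prec\big(\psi^3|\E b|(1+s)^{-2}+\psi^4(1+s)^{-3}\big).
\]
The first part integrates to $O_\prec(N^{-2.06})$, and the second is summable of size $\psi^4$.

Now write the fourth moments as pairings plus a fourth cumulant. The cumulant terms are summable of size $\psi^4$, by the argument for \eqref{eq:cum}. Up to further summable terms of this size, the pairings are as follows.
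\begin{itemize}
\item In $c'$, if the two fields $\bb$ are paired, or the second $\Delta$ is paired with the last $\bb$, then a kernel $\Delta^\circ$ acts on a constant. These pairings vanish.
\item The remaining pairing in $c'$ is \eqref{eq:loop} with $\mathsf A=\int\E[\bb(y)\Delta]\,dy$, whose first moment is $gu$. It equals $-|gu|^2/(2\pi(1+s)^2)$.
\item In $c''$, pair the two kernels and the two fields. Let $\varphi$ be $h_s$ convolved with the covariance function of $\bb$. The two kernels act on the two variables of $\varphi(x-x')$. By \eqref{eq:taylor} we obtain $-g:\nabla^2\varphi(0)$, that is, $(u\cdot gu)\tr g/(2\pi(1+s)^2)$.
\item In $c''$, pair each kernel with the opposite field. Integration over the relative position convolves $h_m$ with $h_{m'}$. We obtain $\mathsf B^2h_s(0)$, that is, $-|gu|^2/(2\pi(1+s)^2)$.
\end{itemize}
The third pairing in $c''$ is subtracted in the covariance. By $(*)$ and Lemma \ref{lem:third}, replacing $n$ by $2n$ changes \eqref{eq:V} by
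\[
\beta\,u\cdot(g\tr g-3g^2)u+O_\prec(N^{-2.05}).
\]
The left side of \eqref{eq:V} is the quadratic form of $g_{nt}$, normalized by $\Sigma_t$ instead of $\Sigma_{nt}$. We have $\Sigma_{2nt}-\Sigma_{nt}\prec N^{-1.02}$, and \eqref{eq:crude} gives $\Sigma_{nt}-\Sigma_t\prec N^{-0.8}$ and $g_{nt}-g_t\prec N^{-1.2}$. This proves \eqref{eq:flowg}.

\paragraph{The mobility.}
Let $J=\E\dot b$. By Lemma \ref{lem:dot}, $\dot\Pi_t$ has norm $O_\prec(|J|)$, while $\dot\Pi_t^\circ$ and $\dot b^\circ$ have norm $O_\prec(\psi|J|)$. Insert \eqref{eq:expand} in the second formula of \eqref{eq:moments}. A leftmost factor $\E\dot\Pi_t$ does not contribute to the expectation. Hence
\[
\frac{\E\dot b_{nt}}n=J+\E[\Delta G\dot b^\circ]+\E[\dot\Pi_t^\circ Gb^\circ]+\E[\Delta G(\E\dot\Pi_t)Gb^\circ]+O_\prec(n^3\psi^3|J|).
\]
By \eqref{eq:cum}, the first two expectations on the right are integrals of summable functions of size $\psi^2|J|$. The third is given by \eqref{eq:loop} with $\mathsf A=\E\dot\Pi_t$. By $(*)$,
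\[
\frac{\E\dot b_{2nt}}{2n}-\frac{\E\dot b_{nt}}n=-\beta gJ+O_\prec(N^{-1.05}|J|).
\]
Return to the original coordinates, and use \eqref{eq:crude} and \eqref{eq:crudemu} to pass from $t$ to $nt$ on the right. Since $\ee$ is arbitrary, \eqref{eq:flowmu} follows.

\paragraph{Closing the induction.}
Part (a) of $\mathbf I(k)$ follows from \eqref{eq:flowS}. The first inequality of (d) follows from \eqref{eq:flowmu}, because the matrix in parentheses is within $2A_0/N$ of $I$. The second follows from \eqref{eq:crudemu} with $n=2$ and Lemma \ref{lem:dot}.

For (b), let $y_1\ge y_2$ be the eigenvalues of $\beta N_{k-1}g_{2^{k-1}}$. By \eqref{eq:flowg}, the ordered eigenvalues of $\beta N_kg_{2^k}$ are
\[
y_i'=y_i+\frac{y_i(1+y_1+y_2-3y_i)}N+O(N^{-1.01}).
\]
Therefore
\begin{equation}\label{eq:eigen}
y_1'\le y_1+\frac{y_1(1-y_1)}N+CN^{-1.01},\qquad y_2'\ge y_2+\frac{y_2(1-y_2)}N-CN^{-1.01}.
\end{equation}
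So the bounds $y_1\le A_0$ and $y_2\ge\frac12$ are each preserved, while $y_2\ge0$ is automatic. This proves $\mathbf I(k)$. Since \eqref{eq:flowS}--\eqref{eq:flowmu} hold along every late sequence, they hold for $k\ge C_1\log N_k$ with $C_1$ large. Proposition \ref{prop:flow} is proved.

\subsection*{Step 5: Kalikow's argument on a large scale}

Kalikow's argument \cite{Kal81} uses that changing one site changes the Green function at that site by a bounded factor. We need a substitute for whole boxes, with constants independent of their size.

\begin{lem}\label{lem:kalikow}
In the setting of Lemma \ref{lem:apriori}, let $r\le L/32$ be large, let $s\ge r^2$ and $z\in r\Z^2$, and let $u\ge1$ be an integer. If $F\ge0$ depends only on the environment in $B(z,ur)$, then
\[
\E\big[\Pi_s(0,B(z,r))F\big]\le e^{Cu}\|F\|_{L^2}\sum_{z'\in r\Z^2}e^{-|z'-z|/r}\,\E\,\Pi_s(0,B(z',r)).
\]
\end{lem}

\begin{proof}
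For $i\ge1$ let $B_i=B(z,(10i-5)r)$, $A_i=B_{i+1}\setminus B_i$ and $S_i=\{|y-z|_\infty=10ir\}$. Call $i$ \emph{good} if:
\begin{enumerate}
\item[(1)] $T(B_{i+1})\le e^{h_1i}r^2$;
\item[(2)] from every point of $S_i$, the walk stays in $A_i$ for $r^2$ steps with probability at least $e^{-h_1i}$;
\item[(3)] from every point of $S_i$, and for every $z'\in S_i\cap r\Z^2$, with probability at least $e^{-h_1i}$ the walk traces a circuit around $B(z',r)$ inside $B(z',3r)$ before leaving $A_i$.
\end{enumerate}
We claim that $\pr(i\text{ is not good})\le e^{-20h_1i}$ if the constant $h_1\ge10$, and then $r$, are large. By Lemma \ref{lem:apriori}(i), the inverse probability of following a path of $O(i)$ grid points, and then making a circuit, has $L^q$ norm at most $e^{C_qi}$. Markov's inequality with $q=100$ handles (3). For (2), follow $S_i$ to a point with the holding property; there is one except with probability $\delta(r)^i$. For (1), repeated attempts to leave along a horizontal ray give
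\[
T(B_{i+1})\le Ci\,\max_{z'}T(B(z',4r))\,\max_{\rm rays}\exp\Big(\sum_{z'\in\rm ray}H_r(z')\Big),
\]
whose $L^q$ norm is at most $e^{C_qi}r^2$. This proves the claim.

Think of the walk as killed at time $\tau_s$. Let $f(y)$ be the probability that the walk from $y$ is killed before hitting $B_i$, and let $f_-$ and $f_+$ be the minimum and maximum of $f$ on $S_i$. Put
\[
W_i=\frac{1-f(0)}{f_+},\qquad\kappa_i=e^{-h_1i}\frac{r^2}{4s},\qquad T=T(B_{i+1}).
\]
Under (2), the walk from $S_i$ is killed before leaving $A_i$ with probability at least $\kappa_i$. So $f_-\ge\kappa_i$. Also $p=\min_{y\in S_i}\Pi_s(y,B_{i+1})$ is a lower bound for $\Pi_s(\cdot,B_{i+1})$ on $B_i$, and hence $p\ge\kappa_i+(1-f_+)p$. Thus
\begin{equation}\label{eq:lower}
\Pi_s(0,B_{i+1})\ge\kappa_iW_i\qquad\text{under (2)}.
\end{equation}

Now let $i$ be good. Outside $B_i$ we have $0\le-\mathcal Lf\le1/s$. Let $f(y)=f_+$ with $y\in S_i\cap B(z',r)$ and $z'\in S_i\cap r\Z^2$. In $B(z',3r)$, $f$ exceeds the harmonic function with the same boundary values by an amount between $0$ and $T/s$. So there is a path from $y$ to the outside of this box on which $f\ge f_+-T/s$. By (3) and optional stopping, $f_-\ge e^{-h_1i}(f_+-T/s)$. Together with (1) and $f_-\ge\kappa_i$, this gives $f_+\le5e^{2h_1i}f_-$. Counting the excursions from $B_i$ to $S_i$, we find
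\begin{equation}\label{eq:upper}
\Pi_s(0,B_i)\le(1-f(0))\frac T{sf_-}\le20e^{4h_1i}\kappa_iW_i .
\end{equation}

Apply \eqref{eq:upper} with the first good index $i\ge u$. The variable $F$ and the goodness of $i-1$ depend on the environment in $B_i$. The variable $W_i$ and the event (2) depend on the environment outside $B_i$. By independence, \eqref{eq:lower} and the Cauchy--Schwarz inequality,
\[
\E\big[\Pi_s(0,B(z,r))F\big]\le C\|F\|_{L^2}\Big(e^{4h_1u}\,\E\Pi_s(0,B_{u+1})+\sum_{i>u}e^{-6h_1i}\,\E\Pi_s(0,B_{i+1})\Big).
\]
This implies the lemma.
\end{proof}

\begin{prop}\label{prop:ballistic}
Let $\eps$ be small and $\lambda\in\mathcal D_k\setminus\mathcal D_{k+1}$. Then $(T)$ holds, $|v_{2^k}|\ge\rho_k/2$, and $|v(\lambda)-v_{2^k}|=o(\rho_k)$ uniformly as $N_k\to\infty$.
\end{prop}

\begin{proof}
The lower bound on $|v_{2^k}|$ follows from (d). Take the base time $2^k$ and $n\asymp N^{1/10}$, and now put $t=n2^k$. By \eqref{eq:crude}, $v_t=v_{2^k}+o(\rho_k)$. In the base coordinates, $b_t^\circ=n\bar Ub^\circ+O_\prec(n^2\psi^2)$, and $n\bar Ub^\circ$ is the first moment of $n\bar U\Delta^\circ\bar U$. By Lemma \ref{lem:linear} we get, in the original coordinates,
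\begin{equation}\label{eq:dominate}
|b_t-tv_t|\prec N^{-0.5}\sqrt t,\qquad|tv_t|\asymp N^{-0.46}\sqrt t .
\end{equation}

Let $\theta=1/(N\sqrt t)$ and $r\asymp R\sqrt t$, and set
\[
F(y)=|b_t(y)-tv_t|+\theta\sum_x\Pi_t(y,x)|x-y|^2e^{\theta|x-y|}.
\]
Split according to the distance travelled up to time $\tau_t$. On $B(z,r)$ this bounds $F$ by a sum $\sum_{u\ge2}F_u$, where $F_u$ depends only on the environment in $B(z,ur)$. By \eqref{eq:dominate} and Lemma \ref{lem:apriori}(iv), we can arrange that $F_2\prec N^{-0.5}\sqrt t$ and $\|F_u\|_{L^2}\le e^{-cuR}\sqrt t$ for $u\ge3$. Let $w>0$ be any bounded function such that $\log w$ is $\theta$-Lipschitz. Since $\theta r\to0$, Lemma \ref{lem:kalikow} gives, for all $s\ge r^2$,
\begin{equation}\label{eq:kal}
\E\,\Pi_s(Fw)(0)\le N^{-0.49}\sqrt t\;\E\,\Pi_sw(0).
\end{equation}

Let $\ell$ be a unit vector with $\ell\cdot v_t>|v_t|/2$. For $\eta>0$ put $\varphi(y)=(e^{\theta\ell\cdot y}+\eta)^{-1}$, and let $w$ be the length of its gradient. Then $\log w$ is $\theta$-Lipschitz, and Taylor's formula gives $\Pi_t\varphi-\varphi\le(F-t\,\ell\cdot v_t)w$. We have the identity
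\begin{equation}\label{eq:commute}
\Pi_s(\Pi_t-I)=\frac ts(\Pi_s-I)\Pi_t .
\end{equation}
Together with \eqref{eq:dominate}, \eqref{eq:kal} and Lemma \ref{lem:apriori}(iv), it implies
\[
\frac{|v_t|}4\,s\,\E\,\Pi_sw(0)\le\E\,\Pi_t\varphi(0)\le C .
\]
Let $\eta\to0$ and $s\to\infty$. We find that $\sum_je^{-\theta\ell\cdot X_j}$ has finite annealed expectation. So the probability of ever reaching $\{x\cdot\ell<-L\}$ decays exponentially in $L$. This holds for an open set of directions $\ell$, which proves $(T)$.

In particular $v_s\to v(\lambda)$ as $s\to\infty$. Apply \eqref{eq:commute} to linear functions. Since $b_t$ is bounded, $\E\Pi_sb_t(0)\to tv(\lambda)$. Then \eqref{eq:kal} with $w=1$ gives $|v(\lambda)-v_t|\le N^{-0.49}t^{-1/2}=o(\rho_k)$.
\end{proof}

For larger drifts we use Kalikow's original argument. The number $\Pi_s(0,y)$ depends on $\om(y,\cdot)$ only through a factor $1/\sum_e\om(y,e)f_e$, where the $f_e>0$ are independent of $\om(y,\cdot)$. Hence
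\[
\E[\Pi_s(0,y)d(y)]=(\lambda+O(\eps^2))\,\E\Pi_s(0,y).
\]
Repeat the last two paragraphs of the proof, with the identity $\Pi_s\mathcal L=(\Pi_s-I)/s$ and with $\theta$ a small multiple of $|\lambda|$. This shows that
\begin{equation}\label{eq:classical}
(T)\text{ holds and }v(\lambda)=\lambda+O(\eps^2)\qquad\text{whenever }|\lambda|\ge C\eps^2 .
\end{equation}
By \eqref{eq:start}, every $\lambda\notin\mathcal D_0$ has $|\lambda|\ge c\eps^{1.02}$, so it is covered by \eqref{eq:classical}.

\subsection*{Step 6: The critical point and the speed}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We claim that $\lambda\mapsto v_{2^k}(\lambda)$ is a diffeomorphism from $\mathcal D_k$ onto the closed disc of radius $\rho_k$. For $k=0$ this follows from \eqref{eq:start}. Assume it for $k$. By (d), the map $v_{2^{k+1}}\circ v_{2^k}^{-1}$ is within $\rho_k/10$ of the identity on this disc, and its derivative is within $\frac12$ of $I$. So it is injective. By the contraction principle its image contains the disc of radius $\rho_{k+1}\le\rho_k/\sqrt2$. This proves the claim.

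The sets $\mathcal D_k$ are thus non-empty, compact and decreasing. By (d), the diameter of $\mathcal D_k$ is at most $2\rho_kN_k^{3A_0}$, which tends to zero. So their intersection is a single point $\lambda_c$. Proposition \ref{prop:ballistic} and \eqref{eq:classical} give (i).

At $\lambda_c$, the statement $\mathbf I(k)$ holds for all $k$. By \eqref{eq:flowS} and (a), $\Sigma_{2^k}$ converges to a positive definite matrix. By the Borel--Cantelli lemma, for a.e.\ $\om$ the event in (c) holds for all large $k$. Given a large time $n$, choose $k$ with $n2^{-k}\asymp N_k^{1/4}$. The martingale argument of Lemma \ref{lem:regular} then gives (ii). Finally, $\lambda_c=O(\eps^2)$ by \eqref{eq:classical}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:speed}]
Let $k_1$ be the last index with $k_1<C_1\log N_{k_1}$. For $\lambda\in\mathcal D_k$ put $z_k=|\beta N_kg_{2^k}-I|$. Since $a_0=\frac12$, \eqref{eq:eigen} gives
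\[
z_k\le\Big(1-\frac1{2N_k}\Big)z_{k-1}+CN_k^{-1.01},\qquad k>k_1 .
\]
Hence $z_k\le Cz_{k_1}(N_0/N_k)^{1/2}+CN_k^{-0.01}$. By \eqref{eq:flowmu},
\begin{equation}\label{eq:product}
N_k\mu_{2^k}=\Big(I+O\Big(\frac{z_{k-1}+N_k^{-0.01}}{N_k}\Big)\Big)N_{k-1}\mu_{2^{k-1}},\qquad k>k_1,
\end{equation}
and these errors are summable, uniformly in $\lambda$. So $N_k\mu_{2^k}(\lambda_c)$ converges to an invertible matrix $M'$. Each $\mu_{2^j}$ is continuous and the sets $\mathcal D_k$ shrink to $\lambda_c$. Therefore
\begin{equation}\label{eq:uniform}
\sup_{\mathcal D_k}|N_k\mu_{2^k}-M'|\to0\qquad\text{as }k\to\infty .
\end{equation}

Summing the last inequality of (d) gives $v_{2^k}(\lambda_c)=O(N_k^{-0.39}\rho_k)$. In particular $\lambda_c$ is interior to every $\mathcal D_k$. Let $\lambda\in\mathcal D_k\setminus\mathcal D_{k+1}$, so that $k\to\infty$ as $\lambda\to\lambda_c$. Let $(\lambda_\theta)_{0\le\theta\le1}$ be the preimage in $\mathcal D_k$ of the segment from $v_{2^k}(\lambda_c)$ to $v_{2^k}(\lambda)$. By Proposition \ref{prop:ballistic}, as $N_k\to\infty$,
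\begin{equation}\label{eq:segment}
\lambda-\lambda_c=\Big(\int_0^1\mu_{2^k}(\lambda_\theta)^{-1}d\theta\Big)\big(v(\lambda)+o(\rho_k)\big),\qquad|v(\lambda)|\asymp\rho_k .
\end{equation}
With \eqref{eq:uniform} this gives $v(\lambda)=(M'+o(1))(\lambda-\lambda_c)/N_k$ and
\begin{equation}\label{eq:log}
\log\frac1{|\lambda-\lambda_c|}=\frac{k\log2}2+O(\log N_k).
\end{equation}
This proves (i), with $M=\frac{\log2}2M'$.

For (ii), let $\mathcal C=\sigma^2I$ and $\eps\to0$. By \eqref{eq:early}, $z_{k_1}\to0$, so the errors in \eqref{eq:product} add up to $o(1)$. Also $N_{k_1}/N_0\to1$. Hence $\mu_{2^k}=(I+o(1))N_0/N_k$, uniformly in $k$ and on $\mathcal D_k$. For $\lambda\in\mathcal D_k\setminus\mathcal D_{k+1}$, \eqref{eq:segment} now gives $v(\lambda)=(I+o(1))(\lambda-\lambda_c)N_0/N_k$, and \eqref{eq:log} holds uniformly. Therefore
\[
\frac{N_k}{N_0}=1+4\beta\sigma^2\eps^2k=(1+o(1))\Big(1+\frac4\pi\sigma^2\eps^2\log\frac1{|\lambda-\lambda_c|}\Big).
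\]
For $\lambda\notin\mathcal D_0$ the assertion follows from \eqref{eq:classical}, since $|\lambda|\ge c\eps^{1.02}$ and $\lambda_c=O(\eps^2)$.
\end{proof}

\end{document}
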